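\documentclass[11pt]{amsart}
\usepackage[hmargin=2.2cm,vmargin=2.2cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Fz}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Determining the spectra of C*-diagonals in classifiable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which finite-dimensional compact spaces are spectra of Cartan subalgebras of classifiable C*-algebras. Given a closed manifold $M$ of dimension at least three and a unital stably finite classifiable C*-algebra $A$, we then find a necessary and sufficient homotopy-theoretic condition for $A$ to have a smooth, locally finite C*-diagonal with spectrum $M$. It always holds for orientable $3$-manifolds, but in general characteristic classes obstruct it. For instance, the Jiang-Su algebra has such a diagonal on $S^d$ exactly when $d\geq 3$, and on a simply connected $4$-manifold exactly when the manifold is spin. The CAR algebra has none on an even-dimensional sphere.
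\end{abstract}

\maketitle

\section{Introduction}

A C*-algebra is called classifiable if it is separable, simple, nuclear, $\cZ$-stable and satisfies the UCT. In the unital stably finite case, such an algebra is determined by its K-groups, the class of its unit, its trace simplex and the pairing of traces with $K_0$ \cite{GLN,EGLN,TWW,CGSTW}. By \cite{Kum,Ren}, a Cartan subalgebra presents a C*-algebra as that of a twisted \'etale groupoid whose unit space is the spectrum of the subalgebra. The subalgebra is a C*-diagonal when the groupoid is principal. Li \cite{Li18} found Cartan subalgebras in all classifiable C*-algebras, and by \cite{ES,IR} one can even find C*-diagonals with trivial twist.

The spaces on which these groupoids live are less well understood. Kumjian \cite{Kum88} found a Cartan subalgebra with spectrum $S^1$ in an AF algebra. Blackadar \cite{Bla} found C*-diagonals of the CAR algebra on the product of $S^1$ and the Cantor space. Various spectra for $\cZ$ appear in \cite{DPS,Li18,OW}. The closest work to ours is Li's paper \cite{Li22}. It shows that the Menger curve occurs in every unital stably finite classifiable C*-algebra with torsion-free $K_0$ and trivial $K_1$, and it asks what can be said about spectra in general. We split this into two questions.

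\begin{question}\label{q:1}
Which compact spaces are spectra of Cartan subalgebras of classifiable C*-algebras?
\end{question}

\begin{question}\label{q:2}
Given such a space, in which classifiable C*-algebras does it occur?
\end{question}

Call an \'etale groupoid, and a C*-diagonal which it defines, \emph{locally finite} if every compact subset generates a compact subgroupoid. This is dynamic asymptotic dimension zero in the sense of \cite{GWY}. The locally finite C*-diagonals on the Cantor space are the AF diagonals, and the C*-diagonals of \cite{Li18,Li22} are locally finite as well. Our first result answers Question~\ref{q:1} in finite dimensions.

\begin{theorem}\label{thm:spaces}
For an infinite compact metrizable space $Z$ of finite covering dimension, the following are equivalent:
\begin{enumerate}
\item[(a)] $Z$ is the spectrum of a Cartan subalgebra of a separable simple C*-algebra.
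\item[(b)] For all $x\in Z$ and all non-empty open $O\subseteq Z$, some open neighbourhood of $x$ is homeomorphic to an open subset of $O$.
\item[(c)] $Z$ is the spectrum of a locally finite C*-diagonal in a unital stably finite classifiable C*-algebra.
\end{enumerate}
\end{theorem}

In particular, a connected polyhedron with more than one point occurs if and only if it is a closed topological manifold. This makes manifolds the basic case of Question~\ref{q:2}. We call a C*-diagonal on a smooth manifold \emph{smooth} if its groupoid acts by local diffeomorphisms.

Let $X$ be a CW complex with a real vector bundle $\xi$ of rank $d$ and a bundle $\cA$ of compact operators. We write $H_*(X)$ for homology with coefficients in the orientation system of $\xi$, and $k_*(X)$ for compactly supported K-homology twisted by $\xi$ and $\cA$. Conventions are such that Poincar\'e duality for a $d$-manifold $M$ with $\xi=TM$ reads $K_i(C_0(M,\cA))\cong k_{d+i}(M)$. If $M$ is closed and $\cA$ is trivialized, then $[M]\in k_d(M)$ denotes the dual of $[1]$. The Atiyah-Hirzebruch spectral sequence for $k_*(X)$ has $H_*(X)$ in the even rows and $0$ in the odd rows. So if $H_i(X)=0$ for $i>d$, there is an edge homomorphism $e\colon k_d(X)\to H_d(X)$.

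\begin{theorem}\label{thm:manifolds}
Let $A$ be a unital stably finite classifiable C*-algebra and $M$ a closed connected smooth manifold of dimension $d\geq3$. The following are equivalent:
\begin{enumerate}
\item[(a)] $A$ has a smooth, locally finite C*-diagonal with spectrum $M$.
\item[(b)] There are a countable connected CW complex $X$ with bundles $\xi$ and $\cA$, a map $\psi\colon M\to X$, an isomorphism $\psi^*\xi\cong TM$ and a trivialization of $\psi^*\cA$ such that
\begin{enumerate}
\item[(X1)] $H_i(X)=0$ for $i>d$, and $H_d(X)$ is torsion-free;
\item[(X2)] there is an isomorphism $k_{d+*}(X)\cong K_*(A)$ which sends $\psi_*[M]$ to $[1]$ and under which all traces of $A$ vanish on $\ker e$.
\end{enumerate}
\end{enumerate}
The implication from (a) to (b) holds for all $d\geq1$.
\end{theorem}

Condition (b) no longer involves dynamics, and the trace simplex plays no role in it beyond (X2). It yields both obstructions and examples.

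\begin{corollary}\label{cor:obs}
Suppose that (a) holds, where $d\geq1$.
\begin{enumerate}
\item There is a homomorphism $K_0(A)\to\Zz$ sending $[1]$ to $\chi(M)$. For every Stiefel-Whitney number of $M$, there is a homomorphism $K_0(A)\to\Zz/2$ sending $[1]$ to that number.
\item If $K_1(A)=0$ and traces separate $K_0(A)$, then $\langle c\,w,[M]\rangle=0\in\Zz/2$ for all $c$ in $H^1(M;\Zz)$ or $H^2(M;\Zz)$ and all polynomials $w$ in the Stiefel-Whitney classes of $M$. In particular, $d\geq3$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:exist}
Suppose that $d\geq3$ and that $TM$ is the pullback of $\alpha\in\pi_d(BSO(d))$ along a map $M\to S^d$ of degree one. If some homomorphism $K_0(A)\to\pi_d(BSO(d))$ kills torsion and sends $[1]$ to $\alpha$, then (a) holds.
\end{corollary}

The hypothesis on $M$ says that $M$ minus a point is parallelizable. If $M$ itself is parallelizable, for instance an orientable $3$-manifold, we may take $\alpha=0$, and every $A$ occurs. For $A=\cZ$, the hypothesis on $K_0$ holds for every $\alpha$. So $\cZ$ has a smooth, locally finite C*-diagonal on $S^d$ if and only if $d\geq3$. It has one on a closed simply connected $4$-manifold if and only if the manifold is spin: one on a K3 surface, but none on $\mathbb{CP}^2$. Every UHF algebra has one on $S^3$, but none on a manifold with $\chi\neq0$.

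The method also covers the stably projectionless algebras considered in \cite{Li22}.

\begin{corollary}\label{cor:spl}
Let $M$ be a closed connected orientable $3$-manifold. Every stably projectionless classifiable C*-algebra with continuous scale has a C*-diagonal whose spectrum is $M$ minus a point. In particular, it has one with spectrum $\Rz^3$.
\end{corollary}

We do not know whether Theorem~\ref{thm:spaces} holds in infinite dimensions, nor whether Corollary~\ref{cor:obs} holds for all C*-diagonals in stably finite algebras. Purely infinite algebras are not treated here.

In \cite{Li18,Li22}, the spectrum is an inverse limit which is produced along with the algebra. We instead keep the space fixed and identify more and more of its points, using local homeomorphisms onto non-Hausdorff spaces. The C*-algebras of such maps are studied in \cite{CHS}. For manifolds, the task is to make the homology of the quotients converge to that of $X$. Below degree $d$ this is done by attaching handles, using the Gromov-Phillips theorem as Haefliger did \cite{Hae}. The difficulty lies in degree $d$, because there are no $(d+1)$-handles. We write an unwanted class as a sum of differences of immersed balls which carry no mass, and we cancel it by inserting copies of these balls into the connecting map (Proposition~\ref{prop:fill}). The zigzags of annuli used for this go back to Po\'enaru \cite{Poe}. The use of thin sets in \S\ref{s:spaces} follows \cite{Lin,KS}.

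\section{Construction of C*-diagonals with prescribed finite-dimensional spectra}\label{s:spaces}

\subsection{Groupoid models}

For a local homeomorphism $\pi\colon Y\to N$, with $Y$ locally compact metrizable and $N$ possibly non-Hausdorff, $R(\pi)=Y\times_NY$ is a principal \'etale groupoid. Let $Z$ be compact metrizable. Given local homeomorphisms $Z\to N_1\to N_2\to\cdots$ with composites $\pi_n\colon Z\to N_n$, each $R(\pi_n)$ is open in the next. We give $G=\bigcup_nR(\pi_n)$ the inductive limit topology.

\begin{lemma}\label{lem:models}
The groupoids $G$ obtained in this way are exactly the second countable, Hausdorff, locally finite, principal \'etale groupoids on $Z$.

Suppose that $Z$ is infinite and finite-dimensional and that $G$ is minimal. Let $O\subseteq Z$ be open and non-empty, and let $\Sigma$ be a twist over $G|_O$. Then $C^*_r(G|_O,\Sigma)$ is classifiable and stably finite, and $C_0(O)$ is a C*-diagonal in it.
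\end{lemma}

\begin{proof}
By compactness, the fibres of $\pi_n$ have bounded size, say at most $b$. So a compact set $C\subseteq R(\pi_n)$ generates the compact groupoid $(C\cup C^{-1}\cup Z)^b$. Conversely, a locally finite principal groupoid is an increasing union of open, relatively compact subgroupoids $G_n\supseteq Z$. As $\overline{G_n}\setminus Z$ is compact and contains no isotropy, $G_n$ is trivial on small open sets. Hence $Z\to Z/G_n$ is a local homeomorphism, and its groupoid is $G_n$.

The algebra $C^*_r(R(\pi_n)|_O,\Sigma)$ is subhomogeneous, and its irreducible representations correspond to the points of $\pi_n(O)$. By \cite{Win04}, its decomposition rank is at most $\dim Z$. So the limit has finite decomposition rank and satisfies the UCT. It is simple and non-elementary because $G$ is minimal and principal and $Z$ is infinite and compact. Hence it is $\cZ$-stable \cite{Win10,Tik}. The last claim follows from \cite{Kum}.
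\end{proof}

Since $G$ is principal, the densely defined lower semicontinuous traces of this algebra correspond to the invariant Radon measures on $O$.

Call a point of $N$ \emph{regular} if it has a compact Hausdorff neighbourhood which is closed in $N$, and \emph{singular} otherwise. A regular point can be separated from every other point. The regular points form an open Hausdorff subset whose compact subsets are closed in $N$.

\subsection{Modification (fold)}

\begin{lemma}\label{lem:fold}
Let $\pi\colon Z\to N$ be a surjective local homeomorphism. Let $C\subseteq N$ be a compact set of regular points, $S$ an open set with $\overline S\subseteq\inte C$, and $g$ a local homeomorphism from a neighbourhood of $\overline S$ into $N\setminus C$. Let $N'$ be obtained by identifying $s$ with $g(s)$ for all $s\in S$. Then $N\to N'$ is a local homeomorphism, and regular points outside $\overline S\cup g(\partial S)$ remain regular.
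\end{lemma}

\begin{proof}
The quotient map is open. It is injective on $N\setminus\overline S$ and on every open subset of $\inte C$ on which $g$ is injective. A regular point outside $\overline S\cup g(\partial S)$ has a compact neighbourhood $C_0$ of regular points which misses this set. The saturation of $C_0$ is $C_0\cup(g^{-1}(C_0)\cap\overline S)$, which is closed.
\end{proof}

Now let $Z$ be as in Theorem~\ref{thm:spaces}(b), with $\dim Z=d$. Then $Z$ has no isolated points. By compactness, there is a countable set $\Gamma$ of homeomorphisms between open subsets of $Z$, closed under composition and inversion, all of whose orbits are dense. Call a set \emph{thin} if it meets the $\Gamma$-orbits in a bounded number of points. Closed thin sets are nowhere dense.

\begin{lemma}\label{lem:thin}
\begin{enumerate}
\item If $C\subseteq O\subseteq Z$ with $C$ compact and $O$ open, there is an open set $V$ with thin boundary such that $C\subseteq V\subseteq\overline V\subseteq O$.
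\item If $F$ is compact and thin and $O\neq\emptyset$ is open, there are finitely many open sets $W_l$ covering $F$ and $\gamma_l\in\Gamma$ such that the sets $\gamma_l\overline{W_l}$ are pairwise disjoint subsets of $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $P$ be the closure of a member of a countable basis, and let $\gamma_0,\dots,\gamma_d\in\Gamma$ map $P$ to pairwise disjoint sets. As $\dim P\leq d$, the functions $f\in C(Z,\Rz)$ for which $(f\gamma_0,\dots,f\gamma_d)$ omits $0\in\Rz^{d+1}$ on $P$ form a dense open set. So the zero set of a generic $f$ meets every orbit in at most $d$ points. Take such an $f$ which is positive on $C$ and negative off $O$, and put $V=\{f>0\}$.

(2) Suppose that $F$ meets every orbit in at most $c$ points. Choose an open $O'\neq\emptyset$ with $q=c(d+1)^2$ pairwise disjoint translates $\delta_jO'\subseteq O$. Cover $F$ by finitely many compact subsets $F_l$, at most $d+1$ of which meet at any point, such that $\gamma_lF_l\subseteq O'$ for some $\gamma_l\in\Gamma$. Every point lies in at most $c(d+1)$ of the sets $\gamma_lF_l$. So their union has a finite cover by compact subsets of $O'$, each meeting at most $c(d+1)$ of them, which splits into $d+1$ families of pairwise disjoint sets. The intersections of these sets with the $\gamma_lF_l$ split into $q$ families of pairwise disjoint compact sets. Apply $\delta_j$ to the $j$th family and pass to small neighbourhoods.
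\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spaces}]
Clearly (c) implies (a). If (a) holds, the Weyl groupoid is minimal, and its bisections give (b).

Assume (b). We consider surjective local homeomorphisms $\pi\colon Z\to N$ such that $R(\pi)$ is locally given by $\Gamma$ and the preimage of the singular set is thin. The identity map is an example. The fibres of $\pi$ have bounded size, so thinness can be tested in $Z$ or in $N$. By Lemma~\ref{lem:fold}, this class of maps is preserved by folding whenever $g$ is locally given by $\Gamma$ and $\partial S$ is thin. We show that for every non-empty open $O\subseteq N$, two such foldings identify every point with a point of $O$.

Choose disjoint compact sets $C_1,C_2\subseteq O$ of regular points with non-empty interiors. Cover $N\setminus O$ by finitely many sets $\pi(U_l)$, where $U_l\subseteq Z$ is open with thin boundary, $\pi$ is injective near $\overline{U_l}$, the set $\overline{U_l}$ misses $\pi^{-1}(C_1\cup C_2)$, and some element of $\Gamma$ moves $\overline{U_l}$ into $\pi^{-1}(\inte C_2)$. Let $F$ be the union of the singular set and the sets $\pi(\partial U_l)$. It is closed, thin and disjoint from $C_1$.

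By Lemma~\ref{lem:thin}, we can cover $\pi^{-1}(F)$ by open sets $W_l$ with thin boundaries, whose closures miss $\pi^{-1}(C_1)$ and have disjoint translates $\gamma_l\overline{W_l}$ in a single sheet over $\inte C_1$. The compact set $N\setminus(O\cup\bigcup_l\pi(W_l))$ consists of regular points and misses all the $\pi(\partial U_l)$. So it is a disjoint union of finitely many compact pieces, each inside some $\pi(U_l)$. Enlarge these pieces to open sets with thin boundaries and disjoint closures inside the regular part of the respective $\pi(U_l)$, and fold them into $C_2$. This does not affect $C_1$. Then fold the sets $\pi(\gamma_lW_l)$ onto the sets $\pi(W_l)$. Now every point has been identified with a point of $O$.

Repeating this for the images of a countable basis of $Z$ produces a minimal groupoid $G$, and (c) follows from Lemma~\ref{lem:models}.
\end{proof}

\section{Non-Hausdorff manifolds and their K-theory}\label{s:K}

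From now on, a \emph{non-Hausdorff manifold} is a second countable space $N$ with a smooth atlas of dimension $d$ which is a finite union of Hausdorff open sets. It may happen to be Hausdorff, and the word manifold alone means that it is. A map is \emph{\'etale} if it is a local diffeomorphism.

Homology is singular homology with coefficients in the orientation system, tensored with a field $\Fz$ where indicated. For open sets $U$ and $U'$ with $U$ Hausdorff, excision and duality give $H_i(U\cup U',U')\cong\check H_c^{d-i}(U\setminus U')$. By induction, $H_i(N)$ and $H_i(N;\Fz)$ vanish for $i>d$. Hence $H_d(N)$ is torsion-free.

The \emph{multiplicity} $m_p(z)$ of $z\in H_d(N)$ at $p\in N$ is its image in $H_d(N,N\setminus\{p\})=\Zz$. A \emph{free ball} is an embedded closed $d$-ball of regular points. Multiplicities are constant on a free ball $V$. If $M$ is closed and $\pi\colon M\to N$ is \'etale, then $\pi^{-1}(V)$ is a finite disjoint union of copies of $V$, and their number is the multiplicity of $\pi_*[M]$ on $V$.

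Write $N=U_0\cup\dots\cup U_r$ with $U_i$ open and Hausdorff. Let $\Delta\cong\Rz^r$ be the open $r$-simplex, and put
\[
E=\{(x,t)\in N\times\Delta:\ t_i<1/(r+2)\text{ whenever }x\notin U_i\}.
\]
This set is open. It is Hausdorff, since every $t\in\Delta$ has a coordinate which is at least $1/(r+1)$. The submersion $E\to N$ has non-empty convex fibres. By a partition of unity, every map from a paracompact space to $N$ lifts to $E$, uniquely up to fibrewise homotopy. So $E\to N$ is a weak homotopy equivalence.

A \emph{formal \'etale map} from a $d$-manifold $Y$ to $N$ is a continuous map $a$ with an isomorphism $TY\cong a^*TN$. The Gromov-Phillips theorem \cite{Gro,Phi} says that if $Y$ has no compact component, then the space of maps from $Y$ which are transverse to a given foliation is weakly equivalent to the space of bundle epimorphisms from $TY$ to its normal bundle. Applying this to the foliation of $E$ by fibres gives the following.

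\begin{lemma}\label{lem:h}
If $Y$ has no compact component, then every formal \'etale map $Y\to N$ is homotopic to an \'etale map. Every loop of formal \'etale maps is homotopic to a smooth loop of \'etale maps.
\end{lemma}

Let $\pi\colon Y\to N$ be a surjective \'etale map from a manifold and $\Sigma$ a twist over $R(\pi)$. Put $K_*(N)=K_*(C^*_r(R(\pi),\Sigma))$. This depends only on the Morita class of the twisted groupoid. An \'etale map which respects the twists induces an open inclusion of groupoids, and hence a map on $K_*$. Each $p\in N$ gives an irreducible representation onto the compact operators, and so a homomorphism $\rk_p\colon K_0(N)\to\Zz$. Over $E$, the twist defines a bundle $\cA$ of compact operators. We put $k_*(N)=k_*(E)$, where $\xi$ is the pullback of $TN$.

\begin{proposition}\label{prop:K}
There are isomorphisms $K_i(N)\cong k_{d+i}(N)$, natural for \'etale maps which respect the twists, under which $\rk_p=m_p\circ e$.
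\end{proposition}

\begin{proof}
For manifolds this is Poincar\'e duality \cite[\S4]{EEK}. It is compatible with Bott periodicity and with push-forward maps \cite{CW}, in particular along \'etale maps.

In general, filter $N$ by open sets whose successive differences are the sets $S$ on which $\{i:x\in U_i\}$ is constant. Over $S$, the inclusion $E\subseteq N\times\Delta$ is the product of $S$ with the inclusion of a convex open set into $\Delta$, so it induces an isomorphism in K-theory. By the five lemma, $K_{i+r}(E)\cong K_{i+r}(N\times\Delta)\cong K_i(N)$. Duality on $E$ now gives the isomorphism.

Let $\phi\colon N\to N'$ be \'etale, and let $E'\subseteq N'\times\Delta'$ be the model for $N'$. Put $E''=\{(x,t,t'):(x,t)\in E,\ (\phi(x),t')\in E'\}$. This manifold is open in $E\times\Delta'$, has convex fibres over $E$, and maps to $E'\times\Delta$ by an \'etale map. So naturality follows from the case of manifolds. Finally, $\rk_p$ corresponds to restriction to the fibre $E_p$, a closed submanifold diffeomorphic to $\Rz^r$. This restriction is dual to $k_d(E)\to k_d(E,E\setminus E_p)=\Zz$, which is $m_p\circ e$.
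\end{proof}

\begin{proof}[Proof that (a) implies (b) in Theorem~\ref{thm:manifolds}]
By Lemma~\ref{lem:models}, the Weyl groupoid comes from surjective \'etale maps $M=N_0\to N_1\to\cdots$ of non-Hausdorff manifolds. Let $X$ be a countable CW model of the mapping telescope, formed from the manifolds $E$ and $E''$ above and equipped with their bundles. Then $H_*(X)=\varinjlim H_*(N_n)$, which gives (X1). Proposition~\ref{prop:K} gives $k_{d+*}(X)\cong K_*(A)$ with $\psi_*[M]\mapsto[1]$. A class in $\ker e$ comes from some $K_0(N_n)$ and has rank zero there in every irreducible representation. The algebra of $R(\pi_n)$ is subhomogeneous, so all its traces vanish on this class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:obs}]
For (1), compose $e$ with evaluation of the Euler class of $\xi$, or of a monomial in its Stiefel-Whitney classes.

For (2), note that the differentials of the spectral sequence lower the degree by at least three. So by (X1), none of them hits $H_{d-1}(X)$ or $H_{d-2}(X)$. A class $c\in H^1(M;\Zz)$ is given by a unitary $u\in C(M)$. A class $c\in H^2(M;\Zz)$ is the Chern class of a line bundle $L$, and all traces of $A$ vanish on $[L]-[1]$. By assumption, $[u]$ and $[L]-[1]$ vanish in $K_*(A)$. Their leading terms in the spectral sequence are $\pm\psi_*(c\cap[M])$. Hence $\psi_*(c\cap[M])=0$, and we evaluate $w(\xi)$ on this class. If $d\leq2$, then $w=1$ and a generator $c$ of $H^d(M;\Zz)$ violate the conclusion.
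\end{proof}

\section{Building blocks and their modifications}\label{s:blocks}

In \S\ref{s:blocks}--\S\ref{s:limit} we fix the following data:
\begin{itemize}
\item a countable connected CW complex $X$ with bundles $\xi$ and $\cA$, where $d\geq3$, such that (X1) holds;
\item a closed connected $d$-manifold $M$ with a map $\psi\colon M\to X$ and an isomorphism $TM\cong\psi^*\xi$;
\item a non-empty metrizable Choquet simplex $T$ and a homomorphism $v\colon H_d(X)\to\Lambda$ with $v(\psi_*[M])=1$, where $\Lambda=\operatorname{Aff}(T)$.
\end{itemize}

A \emph{marking} of $N$ is a continuous map $\psi\colon N\to X$ with an isomorphism $TN\cong\psi^*\xi$. We write $H_*(X,N)$ for the homology of the mapping cone of $\psi$. Markings pull back along \'etale maps. A \emph{morphism} $N\to N'$ is an \'etale map together with a homotopy from the marking of $N$ to the pulled-back marking which is stationary outside finitely many disjoint free balls.

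A \emph{block} is a marked non-Hausdorff manifold $N$ such that
\begin{enumerate}
\item[(B1)] $H_*(N)$ is finitely generated and the regular points are dense;
\item[(B2)] for every field $\Fz$, a class in $H_d(N;\Fz)$ vanishes if its multiplicity vanishes at all regular points.
\end{enumerate}
So $M$ is a block, and removing finitely many disjoint free balls from a block gives a block. A class in $H_d(N;\Rz)$ is \emph{positive} if it is non-zero and its multiplicities at all regular points are non-negative.

\subsection{Gluing}

Let $W$ and $N$ be non-Hausdorff manifolds, $W_0\subseteq W$ open and $g\colon W_0\to N$ \'etale. Assume that $W$ is covered by open sets $O$ such that $g$ is injective on $O\cap W_0$. Then $N\cup_gW$ is locally Euclidean and contains $N$ as an open subset, and the map from $W$ is \'etale.

Moreover, $N\cup_gW$ is a homotopy pushout. By \cite[Theorem~6]{McC}, it suffices to check that the map from the double mapping cylinder is a weak equivalence over each member of a basis. This is clear over open subsets of $N$. Over the image $O'$ of a set $O$ as above, we obtain the double mapping cylinder of $O'\cap N\leftarrow W_1\to O\cup W_1$, where $W_1=g^{-1}(O'\cap N)$. Now $O\cup W_1$ is the homotopy pushout of $W_1\leftarrow O\cap W_0\to O$, and $O\cap W_0\to O'\cap N$ is a homeomorphism. So the cylinder is weakly equivalent to $O$, as required.

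\begin{lemma}\label{lem:attach}
Let $N$ be a block. Suppose that $W\subseteq\Rz^d$ is bounded and open, that $g$ is \'etale on a neighbourhood of $\overline{W_0}$, that $H_*(W,W_0)$ is finitely generated, and that $W\setminus W_0$ is connected with non-empty interior. Then $N'=N\cup_gW$, with any extension of the marking, is a block.

Interior points of $W\setminus W_0$ are regular, and regular points of $N$ outside $g(\partial W_0)$ remain regular. If $W\setminus W_0$ is compact, then $H_d(N',N)=\Zz$, detected by the multiplicity at any of its interior points. Otherwise $H_d(N',N)=0$.
\end{lemma}

\begin{proof}
Compactness of $\overline W$ gives a finite cover of $N'$ by Hausdorff open sets. A free ball of $N$ which misses $g(\partial W_0)$ has compact preimage in $W_0$, so it is closed in $N'$. The set $g(\partial W_0)$ meets every free ball in a compact nowhere dense set, so regular points are dense. We have $H_i(N',N)\cong H_i(W,W_0)\cong\check H^{d-i}_c(W\setminus W_0)$. This gives the last statement and (B1). A class as in (B2) therefore comes from $N$, where its multiplicities vanish at a dense set of regular points. So it is zero.
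\end{proof}

\subsection{Cells and bubbles}

We will need to attach $d$-cells without creating positive classes, and we use the following device. Glue an open ball to $N$ along one half of it. The resulting block $N^+$ is weakly equivalent to $N$. Let $B_0$ be a small ball around a point $q_0$ in the other half. Then $N^+\setminus\{q_0\}\simeq N\vee S^{d-1}$, so there is a homomorphism $\ell\colon H_{d-1}(N^+\setminus\{q_0\})\to\Zz$ which kills $H_{d-1}(N)$ and sends $\partial B_0$ to $1$.

Suppose that $N'$ arises by attaching balls with centres $q_1,\dots,q_n$ along collars of spheres in $N^+\setminus\{q_0\}$ on which $\ell=1$. Applying $\ell$ to the boundary of a class $w\in H_d(N';\Rz)$ gives
\begin{equation}\label{e:link}
m_{q_0}(w)+m_{q_1}(w)+\dots+m_{q_n}(w)=0.
\end{equation}
If $w$ is positive, all these multiplicities vanish. So every positive class of $N'$ comes from a positive class of $N$. We then say that $N'$ has \emph{no new positive classes}.

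\begin{lemma}\label{lem:cell}
Let $N$ be a block and $0\leq k\leq d$. Let $a\colon S^{k-1}\to N$ be a map and $b\colon D^k\to X$ an extension of $\psi a$. There is a block $N'\supseteq N$ with no new positive classes which is weakly equivalent, under $N$ and over $X$, to $N\cup_ae^k$. For $k=d$, it arises as above with $n=1$.
\end{lemma}

\begin{proof}
A trivialization of $b^*\xi$ turns $a$ into a formal \'etale map from $(\Rz^k\setminus\{0\})\times\Rz^{d-k}$ to $N$. Make it \'etale by Lemma~\ref{lem:h}, and use it to attach $W=\{|x|<2,\ |y|<1\}$ along $\{|x|>1\}$. The marking extends by the homotopy extension property. For $k<d$, we have $H_d(N';\Rz)=H_d(N;\Rz)$. For $k=d$, first replace the cell by its boundary connected sum with $B_0$, which does not change its homotopy class in $N^+$. Choose the trivialization to be the standard one on $B_0$, and apply Lemma~\ref{lem:h} in $N^+\setminus\{q_0\}$.
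\end{proof}

An \emph{\'etale ball} in $N$ is an \'etale map defined near $D^d$. A \emph{bubble} is a pair $(g,g')$ of \'etale balls which agree near $\partial D^d$. The cycle $g-g'$ defines a class $[g,g']\in H_d(N)$. The bubble is \emph{null} if the two pulled-back markings of $D^d$ are homotopic relative to a neighbourhood of the boundary.

\begin{lemma}\label{lem:bubble}
Let $z\in H_d(N)$ be represented by a map $\alpha\colon S^d\to N$ such that $\psi\alpha$ is null-homotopic. There is a block $N'\supseteq N$ with no new positive classes, in which $z$ is a sum of classes of null bubbles, such that $H_d(X,N)\to H_d(X,N')$ is injective.
\end{lemma}

\begin{proof}
Start with the projection $D^d\times S^1\to B_0\subseteq N^+$, and take its boundary connected sum with $\alpha$ and a null-homotopy of $\psi\alpha$. We obtain a map $\sigma\colon S^{d-1}\times S^1\to N^+\setminus\{q_0\}$ which represents $\pm z$ in $N^+$, and an extension $\Theta\colon D^d\times S^1\to X$ of $\psi\sigma$. The bundle $\Theta^*\xi$ has a trivialization which is the standard one on $B_0$.

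By Lemma~\ref{lem:h} and homotopy extension, we may assume that we have a smooth loop of \'etale maps $\sigma_s\colon\Rz^d\setminus\{0\}\to N^+\setminus\{q_0\}$ and a loop of markings $\Theta_s$ of $\Rz^d$, such that $\Theta_s$ is pulled back along $\sigma_s$ on $\{|x|\geq1\}$. Each sphere $\sigma_s|_{S^{d-1}}$ has $\ell=1$.

Let $\chi$ be a smooth function which is $1$ near $[0,1]$ and $0$ near $[2,\infty)$. For a sufficiently fine cyclic subdivision $s_1,\dots,s_n$ of $S^1$, all the maps
\[
a_{l,\lambda}(x)=\sigma_{s_l+\lambda\chi(|x|)(s_{l+1}-s_l)}(x)\qquad(0\leq\lambda\leq1)
\]
are \'etale near $\{1\leq|x|\leq2\}$. For each $l$, attach a ball to $N^+$ along $\sigma_{s_l}|_{\{1<|x|<2\}}$, with marking $\Theta_{s_l}$. Call the result $N'$, and let $c_l$ be the $l$th new unit ball.

The pairs $(a_{l,1}\cup c_{l+1},\ a_{l,0}\cup c_l)$ are bubbles. They are null, by means of the homotopy $a_{l,\lambda}$ on the shell and $\Theta_{s_l+\lambda(s_{l+1}-s_l)}$ on the unit ball. In the sum of their classes the $c_l$ cancel, and the shells form a cycle homotopic to $\sigma$. So the sum is $\pm z$, and we can correct the sign by exchanging the entries. Each $c_l$ has the same class in $H_d(X,N^+)$ as $B_0$, namely zero. This gives the injectivity, and \eqref{e:link} gives the statement about positive classes.
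\end{proof}

\subsection{Weights and modification (cell)}

A \emph{weighting} of a block $N$ consists of finitely many distinct regular points $p_j$ and strictly positive $\mu_j\in\Lambda$ such that
\begin{enumerate}
\item[(W1)] $v(\psi_*z)=\sum_jm_{p_j}(z)\mu_j$ for all $z\in H_d(N)$;
\item[(W2)] no positive class has multiplicity zero at all the $p_j$.
\end{enumerate}
A single point of weight $1$ is a weighting of $M$. Our blocks will come with a composite of morphisms $\pi\colon M\to N$. A weighting then defines a positive map
\[
\Phi\colon C(M,\Rz)\to\Lambda,\qquad\Phi(f)=\sum_j\sum_{x\in\pi^{-1}(p_j)}f(x)\mu_j,
\]
which is unital by (W1). In the following, $\cF\subseteq C(M,\Rz)$ is a given finite set and $\ve>0$. We say that $\Phi'$ is \emph{close} to $\Phi$ if $\|\Phi'(f)-\Phi(f)\|<\ve$ for all $f\in\cF$.

\begin{lemma}\label{lem:weights}
Let $\cO$ be a finite family of non-empty open subsets of a weighted block $N$. There is another weighting, with $\Phi'$ close to $\Phi$, such that every $O\in\cO$ contains some $p_j$ and the $m_{p_j}$ generate $\operatorname{Hom}(H_d(N),\Zz)$.
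\end{lemma}

\begin{proof}
By (B2) for the prime fields, the multiplicities at finitely many regular points generate $\operatorname{Hom}(H_d(N),\Zz)$. Let $H\subseteq H_d(N;\Rz)$ be the common kernel of the given $m_{p_j}$. By (W2) and compactness of the unit sphere of $H$, there is a finite set $S$ of further regular points such that every non-zero $w\in H$ has negative multiplicity at some point of $S$. Enlarge $S$ to meet the two requirements of the lemma. By Stiemke's theorem of the alternative, there are $\lambda_p>0$ such that $\sum_{p\in S}\lambda_pm_p$ vanishes on $H$. So $\sum_{p\in S}\lambda_pm_p+\sum_j\lambda_jm_{p_j}=0$ for suitable $\lambda_j\in\Rz$. For small $\delta>0$, give $p\in S$ the weight $\delta\lambda_p$ and give $p_j$ the weight $\mu_j+\delta\lambda_j$.
\end{proof}

\begin{lemma}[Modification (cell)]\label{lem:modcell}
Let $N$ be a weighted block. There is a weighted block $N'\supseteq N$, with $\Phi'$ close to $\Phi$, such that $\ker(H_i(N)\to H_i(X))$ dies in $H_i(N')$ for all $i<d$, and the image of $H_*(N')$ contains a given finite subset of $H_*(X)$.
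\end{lemma}

\begin{proof}
Attaching cells of dimension at most $d$ makes $N\to X$ $d$-connected. By (B1) and (X1), finitely many of these cells achieve the two homological requirements. Realize them one at a time by Lemma~\ref{lem:cell}, moving the $p_j$ slightly so that they stay regular. This preserves (W2), and only $d$-cells affect (W1). After attaching a $d$-cell, the difference between the two sides of (W1) vanishes on the old classes. As $\Lambda$ is divisible, it equals $m_{q_1}(\cdot)\lambda$ for some $\lambda\in\Lambda$. By \eqref{e:link}, we may give $q_0$ a large constant weight $L$ and give $q_1$ the weight $L+\lambda$. These two points are not in the image of $M$.
\end{proof}

\section{Further modification leading to control of top homology and traces}\label{s:fill}

\begin{proposition}[Modification (fill)]\label{prop:fill}
Let $N$ be a weighted block, $C\subseteq N$ compact, $\cO$ a finite family of non-empty open subsets of $N$, and $a\in\Lambda$. There are a weighted block $N'$ and a morphism $\phi\colon N\to N'$ such that
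\begin{enumerate}
\item[(F1)] $\phi_*$ vanishes on the kernel of $\psi_*\colon H_d(N)\to H_d(X)$;
\item[(F2)] $\phi(C)\subseteq\phi(O)$ for all $O\in\cO$;
\item[(F3)] $\Phi'$ is close to $\Phi$, and $a$ lies in the range of $\Phi'$;
\item[(F4)] $\nu(f)\leq\max\Phi(f)+\ve$ for all $f\in\cF$ and all $R(\phi\pi)$-invariant probability measures $\nu$ on $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Preparations.} Let $\delta>0$ be small compared with $\ve$. We may assume that the weighting is as in Lemma~\ref{lem:weights}, and we write $m_j=m_{p_j}$. As $H_d(X)$ is torsion-free, $\ker\psi_*$ is a direct summand of $H_d(N)$. Let $z_1,\dots,z_r$ be a basis of it. There are integers $a_{jl}$ with
\begin{equation}\label{e:dual}
\sum_jm_j(z_{l'})a_{jl}=\begin{cases}1&\text{if }l=l',\\0&\text{otherwise.}\end{cases}
\end{equation}
Choose disjoint free balls $V_j$ around the $p_j$, with $V_j\subseteq O$ whenever $p_j\in O\in\cO$. Take them so small that every $f\in\cF$ varies by less than $\delta$ on each component of $\pi^{-1}(V_j)$. After a homotopy supported in slightly larger free balls, and in suitable coordinates, the marking is constant near the $V_j$. It is given there by a fixed point $x_0\in X$ and a fixed frame.

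\emph{Step 2: An auxiliary fibration.} Only weak homotopy types matter in this step. Regard $v$ as a degree $d$ cohomology class of $X$ with coefficients in $\Lambda$, twisted by the orientation system. Let $X'\to X$ be the fibration with this $k$-invariant, and let $F=K(\Lambda,d-1)$ be its fibre over $x_0$. A lift of a map $Y\to X$ to $X'$ determines an extension $\bar v\colon H_d(X,Y)\to\Lambda$ of $v$, and every extension arises from a lift.

Since $d\geq3$, we have $H_d(F)=0$. So by the Serre spectral sequence, the kernel of $H_d(X')\to H_d(X)$ is the image of a homomorphism
\[
t\colon H_1(X;\Zz)\otimes\Lambda\to H_d(X'),
\]
where $H_1(X;\Zz)$ is untwisted. If the loop $\gamma$ preserves the orientation of $\xi$, then $t(\gamma\otimes\lambda)$ is the class swept out by transporting a sphere of class $\lambda$ in $F$ around $\gamma$. Such tensors generate, because $\Lambda$ is divisible.

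Put $U=N\setminus\bigcup_j\inte V_j$. The sequence
\[
H_d(N)\to H_d(X)\oplus H_d(N,U)\to H_d(X,U)
\]
is exact. So by (W1), there is an extension $\bar v$ with $\bar v[V_j]=\mu_j$. The corresponding lift $U\to X'$ sends $\partial V_j$ to a sphere of class $\mu_j$ in $F$. The part of $z_l$ in $U$ defines a class in $H_d(X',F)$, whose boundary is $\pm\sum_jm_j(z_l)\mu_j=0$. This class therefore comes from a unique $y_l\in H_d(X')$. As $y_l$ maps to $\psi_*z_l=0$, it lies in the image of $t$.

\emph{Step 3: Types.} With the strict order, $\Lambda$ is a dimension group, hence a direct limit of simplicial groups \cite{EHS}. So we can write
\[
\mu_j=\sum_kn_{jk}\theta_k,
\]
with finitely many strictly positive $\theta_k\in\Lambda$ and integers $n_{jk}\geq0$, in such a way that finitely many given integer relations $\sum_jc_j\mu_j=0$ or $\sum_jc_j\mu_j>0$ imply $\sum_jc_jn_{jk}=0$ or $\sum_jc_jn_{jk}\geq0$, respectively, for all $k$. In the strict inequalities the $c_j$ may be real, by rational approximation from below. We may also add further strictly positive elements to the list of the $\mu_j$. Finally, by including inequalities saying that a large multiple of each listed element dominates their sum, and discarding unused $k$, we get $n_{jk}>0$ for all $j,k$.

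Put $r_j=\#\pi^{-1}(p_j)$ and $f_j=\sum_{x\in\pi^{-1}(p_j)}f(x)$. Then $\sum_jr_j\mu_j=1$ and $\sum_jf_j\mu_j=\Phi(f)$. So we can arrange, for all $k$, $l$ and $f\in\cF$, that
\begin{equation}\label{e:types}
\sum_jm_j(z_l)n_{jk}=0,\qquad\sum_jf_jn_{jk}\leq(\max\Phi(f)+\delta)\sum_jr_jn_{jk}.
\end{equation}
We also arrange that $a$ is an integer combination of the $\theta_k$, and that $y_l=\sum_kt(\gamma_{lk}\otimes\theta_k)$ for orientation-preserving loops $\gamma_{lk}$.

\emph{Step 4: Identifying holes.} In $\inte V_j$ choose disjoint round balls, called \emph{holes}, with $n_{jk}$ of them of \emph{type} $k$. Identify each hole with $\{|x|\leq3\}$, and let all holes carry the same constant marking. For each pair $(j,k)$, select one hole of type $k$ in $V_j$. Homotope the marking so that, in a shell around this hole, it runs radially through the loop $\prod_l\gamma_{lk}^{-a_{jl}}$. It can be kept unchanged on the hole itself because the loop preserves orientation.

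Let $N_1$ be obtained from $N$ by identifying the interiors of all holes of the same type. By the gluing statement in \S\ref{s:blocks}, this attaches $1$-cells up to weak equivalence, so $H_d$ is unchanged for all coefficients. Regular points off the boundaries of the holes stay regular, and so $N_1$ is a block. Let $U_1$ be $N_1$ with the ball $\{|x|\leq1\}$ of each type removed.

The multiplicity of a class $w$ on the ball of type $k$ is $\sum_jm_j(w)n_{jk}$. So by \eqref{e:types}, $z_l$ comes from a class $z_l'\in H_d(U_1)$. Moreover, $U_1$ has no positive class. Indeed, such a class $w$ would have $m_j(w)\geq0$ and $\sum_jm_j(w)n_{jk}=0$. Then all $m_j(w)$ would vanish, and so would $w$.

Since $\mu_j=\sum_kn_{jk}\theta_k$, the lift $U\to X'$ extends to $U_1$ as follows. Map $V_j$ minus its holes and shells into $F$, so that every hole of type $k$ is surrounded by the same sphere of class $\theta_k$. Then transport these spheres through the shells. The corresponding $\bar v$ takes the value $\theta_k$ on the removed ball of type $k$. By \eqref{e:dual}, the image of $z_l'$ in $H_d(X')$ is
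\[
y_l-\sum_{j,k,l'}m_j(z_l)\,a_{jl'}\,t(\gamma_{l'k}\otimes\theta_k)=0.
\]

\emph{Step 5: Bubbles.} Attach cells of dimension at most $d$ to $U_1$ over $X'$, so that the map to $X'$ becomes $d$-connected. By the relative Hurewicz theorem, each $z_l'$ is then represented by a sphere which is null-homotopic in $X'$, and hence in $X$. Finitely many of the cells suffice for this, and $\bar v$ extends over them because they lift to $X'$. Realize them by Lemma~\ref{lem:cell}, and then apply Lemma~\ref{lem:bubble}. We obtain a block $U_2\supseteq U_1$ such that
\begin{itemize}
\item $U_2$ has no positive class;
\item $\bar v$ extends to $H_d(X,U_2)$;
\item each $z_l'$ is a sum of classes of null bubbles in $U_2$.
\end{itemize}

\emph{Step 6: Refilling the holes.} Let $D_x$ run through the components of the preimages in $M$ of the balls $\{|x|\leq2\}$ in the holes, indexed by their centres. Put $M_0=M\setminus\bigcup_xD_x$. Form a finite list of \'etale balls in $U_2$ consisting of
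\begin{itemize}
\item both entries of every bubble from Step 5;
\item balls whose interiors cover the image of the part of $C$ outside the balls $\{|x|<2\}$;
\item the composites $D^d\to M\to N_1$ for finitely many embedded balls in $M$ which map into $U_1$ and whose interiors cover $\overline{M_0}$.
\end{itemize}
Let $L$ be a large integer. In $\{0<|x|<2\}$ choose disjoint closed round balls, called \emph{sockets}, and assign an \'etale ball to each. There are two kinds. Every member of the list is assigned to $L$ \emph{fixed} sockets. Every occurrence of a bubble $(g,g')$ in Step 5 gets $2\max|a_{jl}|$ \emph{switchable} sockets. By default, half of these carry $g$ and half carry $g'$.

As $X$ is connected, there is a marking of $\Rz^d$ with the following properties. It is the constant marking on $\{|x|\geq2\}$, it is homotopic to the constant marking relative to this set, and near each socket it is pulled back along the default \'etale ball. To match the frames, we precompose an \'etale ball (and its alternative) with a reflection if necessary.

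For each type $k$, attach to $U_2$ a copy of $\{|x|<5/2\}$ with slightly shrunk sockets removed, carrying this marking. Attach it along the shell $\{2<|x|<5/2\}$ of type $k$, and along the collars of the sockets by means of the assigned \'etale balls. The sockets are shrunk so little that $g=g'$ on these collars. By Lemma~\ref{lem:attach}, the result $N'$ is a block. Let $P_k\subseteq N'\setminus U_2$ be the new compact piece of type $k$, and give its centre $p_k'$ the weight $\theta_k$.

A \emph{filling of type $k$} is an \'etale map $\{|x|\leq2\}\to N'$ which is the identity on $P_k$ and is given on each socket by the default or, if the socket is switchable, by either entry of its bubble. The bubbles are null, so every filling pulls the marking back to one which is homotopic to the constant marking relative to the boundary.

The group $H_d(N',U_2)$ is freely generated by the default fillings, and $\bar v$ takes the value $\theta_k$ on the one of type $k$. This proves (W1) for $N'$. A positive class with multiplicity zero at all $p_k'$ would come from $U_2$, so (W2) holds as well.

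Define $\phi$ outside the balls $\{|x|\leq2\}$ as the map $N\to N_1$, which takes values in $U_1\subseteq N'$ there. In each hole, define $\phi$ by a filling of the type of that hole. We use the default filling in all but one hole of each $V_j$. In the remaining hole, we set the switches so that the filling differs from the default by the class $-\sum_la_{jl}z_l'$. Then $\phi$ is a morphism.

\emph{Step 7: Verification.} Let $\phi_0$ be defined like $\phi$, but with default fillings everywhere. It factors through $N_1$, so $\phi_{0*}z_l=z_l'$. By \eqref{e:dual},
\[
\phi_*z_l=z_l'-\sum_jm_j(z_l)\sum_{l'}a_{jl'}z_{l'}'=0.
\]
This is (F1).

The set $\phi(C)$ lies in the union of the $P_k$ and the images of the listed balls. A filling of type $k$ covers $P_k$ and all listed balls, and each $O\in\cO$ contains holes of every type. This gives (F2).

The preimage of $p_k'$ in $M$ consists of the centres of the $D_x$ of type $k$. So $\|\Phi'(f)-\Phi(f)\|\leq\delta$ for $f\in\cF$. Every type occurs in $M$, so the range of $\Phi'$ contains all $\theta_k$, and hence $a$. This is (F3).

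Let $\nu$ be as in (F4). Two subsets of $M$ have the same measure if they are parametrized by open embeddings which agree after composition with $\phi\pi$. Each $D_x$ contains $L$ disjoint copies of every listed ball, so each such copy has measure at most $1/L$. Let $M_1$ be the union of $M_0$ and the interiors of the switchable sockets in all the $D_x$. Then $\nu(M_1)\leq c/L$, where $c$ does not depend on $L$. The sets $D_x\setminus M_1$ of a given type $k$ all have the same measure $t_k$. So by \eqref{e:types},
\[
\int_{M\setminus M_1}f\,d\nu\leq\sum_kt_k\sum_jn_{jk}(f_j+\delta r_j)\leq(\max\Phi(f)+2\delta)\,\nu(M\setminus M_1).
\]
For large $L$, this gives (F4).
\end{proof}

\section{Construction of C*-diagonals with manifold spectra}\label{s:limit}

\begin{theorem}\label{thm:real}
For the data fixed in \S\ref{s:blocks}, there are a smooth, minimal, locally finite, principal \'etale groupoid $G$ on $M$ and an affine homeomorphism $\tau\mapsto\nu_\tau$ from $T$ onto its invariant probability measures, with the following property.

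For every non-empty open $O\subseteq M$ and every trivialization of $\psi^*\cA|_O$, there are a twist $\Sigma$ over $G|_O$ and an isomorphism $K_*(C^*_r(G|_O,\Sigma))\cong k_{d+*}(X)$. Under this isomorphism, the trace defined by $\nu_\tau|_O$ is $x\mapsto v(e(x))(\tau)$. If $O=M$, then $[1]$ corresponds to $\psi_*[M]$.
\end{theorem}

\begin{proof}
Starting from $N_0=M$, apply modifications (cell) and (fill) alternately, with $\ve=2^{-n}$ in step $n$. We obtain morphisms $N_n\to N_{n+1}$, composites $\pi_n\colon M\to N_n$, and maps $\Phi_n$. We make the following choices along the way.
\begin{itemize}
\item The finite subsets of $H_*(X)$ used in (cell) exhaust this countable group.
\item The family $\cO$ consists of the images of the first $n$ members of a countable basis of $M$.
\item The set $C$ contains $\pi_n(M)$ and the images of the first $n$ members of a countable compact cover of each earlier block.
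\item The elements $a$ run through a dense sequence in $\Lambda$, each occurring infinitely often.
\item The sets $\cF$ increase and have dense union. After each application of (fill), we add to $\cF$ a function which $\Phi'$ maps to $a$.
\end{itemize}
Let $G=\bigcup_nR(\pi_n)$. By (F2), every point of every $N_n$ eventually lands in the image of any given non-empty open subset of $M$. In particular, $G$ is minimal.

The maps $\Phi_n$ converge pointwise to a positive unital map $\Phi$, which has dense range by (F3). Define $\nu_\tau^n(f)=\Phi_n(f)(\tau)$ and $\nu_\tau(f)=\Phi(f)(\tau)$. The measure $\nu^n_\tau$ is $R(\pi_m)$-invariant for $m\leq n$, so $\nu_\tau$ is $G$-invariant. The map $\tau\mapsto\nu_\tau$ is continuous and affine, and it is injective because $\Phi$ has dense range. By (F4), every invariant probability measure $\nu$ satisfies $\nu(f)\leq\max_\tau\nu_\tau(f)$ for all $f$. By the Hahn-Banach theorem, $\nu=\nu_\tau$ for some $\tau$.

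The markings and their homotopies define a map from the mapping telescope of the $N_n$ to $X$. By Lemma~\ref{lem:modcell}, (F1) and (X1), it induces an isomorphism on $H_*$. By the spectral sequence, it also induces an isomorphism on $k_*$.

Regard $\cA$ as a principal $PU$-bundle, where $PU$ is the projective unitary group of a separable Hilbert space. Let $\pi\colon Y\to N_n$ be \'etale, and suppose that the pullback of $\cA$ to $Y$ is trivialized. Comparing trivializations gives a continuous cocycle $R(\pi)\to PU$. Pulling back the unitary group along it gives a twist. The homotopies belonging to our morphisms are supported in free balls, so they identify the pulled-back bundles and make these twists compatible. In particular, we obtain a twist $\Sigma$ over $G|_O$.

Choose such maps $Y_n\to N_n$ which are surjective. In the limit groupoid on $O\sqcup\bigsqcup_nY_n$, the set $O$ meets every orbit. Hence Morita invariance and Proposition~\ref{prop:K} give
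\[
K_*(C^*_r(G|_O,\Sigma))\cong\varinjlim K_*(N_n)\cong\varinjlim k_{d+*}(N_n)\cong k_{d+*}(X).
\]
If $O=M$, this sends $[1]$ to $\psi_*[M]$.

Finally, let $x$ be a $K_0$-class of the algebra of $R(\pi_m)|_O$. For $n\geq m$, the trace defined by $\nu^n_\tau|_O$ takes the value $\sum_j\rk_{p_j}(x)\mu_j(\tau)$ on $x$, where $p_j$ and $\mu_j$ form the weighting of $N_n$. By Proposition~\ref{prop:K} and (W1), this value is $v(e(x))(\tau)$. These traces converge pointwise to the trace defined by $\nu_\tau|_O$, which therefore takes the same value.
\end{proof}

\begin{proof}[Proof that (b) implies (a) in Theorem~\ref{thm:manifolds}]
Let $T=T(A)$. By (X2), the pairing $K_0(A)\to\Lambda$ factors through the subgroup $e(k_d(X))$ of $H_d(X)$. As $\Lambda$ is divisible, it extends to a homomorphism $v\colon H_d(X)\to\Lambda$, and $v(\psi_*[M])=1$. Apply Theorem~\ref{thm:real} with $O=M$. By Lemma~\ref{lem:models}, $C^*_r(G,\Sigma)$ is unital, stably finite and classifiable, with C*-diagonal $C(M)$. It has the same K-groups, unit class, traces and pairing as $A$. So it is isomorphic to $A$.
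\end{proof}

\section{Constructing complexes with prescribed twisted K-homology}

\begin{lemma}\label{lem:X}
Let $d\geq3$, let $G_0$ and $G_1$ be countable abelian groups, and let $\kappa\colon G_0\to\pi_d(BSO(d))$ be a homomorphism which kills torsion. There is a countable connected complex $X\supseteq S^3$, with bundles $\xi$ and $\cA$, such that
\begin{enumerate}
\item (X1) holds, $k_{d+i}(X)\cong G_i$ for $i=0,1$, and $\ker e$ is the torsion subgroup of $G_0$;
\item $\xi$ is spin and trivial on $S^3$, and $k_*(S^3)=0$;
\item every $u\in G_0$ is the image of the generator of $\tilde K_d(S^d)$ under a map $a\colon S^d\to X$ such that $a^*\cA$ is trivial and $a^*\xi=\kappa(u)$;
\item if $d=3$, then $H_3(X)=\Zz[S^3]\oplus e(k_3(X))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cA$ over $S^3$ have a generator as its Dixmier-Douady class. Then the differential $H_3(S^3)\to H_0(S^3)$ is an isomorphism. So $k_*(S^3)=0$, and likewise $k_*(S^3\times S^{d-2})=0$ for the pulled-back twist.

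Let $G_t$ be the torsion subgroup of $G_0$. Choose a free resolution $0\to F_1\to F_0\to G_0/G_t\to0$ and a lift $\theta\colon F_0\to G_0$. Put
\[
Y=S^3\vee M(G_t,d-2)\vee M(G_1,d-1)\vee\bigvee S^d,
\]
with one $d$-sphere for each element of a basis of $F_0$. Here $M(H,n)$ is a complex with one $0$-cell and further cells in dimensions $n$ and $n+1$, whose only non-zero reduced homology group is $H$ in degree $n$. Let $\cA$ be trivial outside $S^3$. Let $\xi$ be given by $\kappa\theta$ on the $d$-spheres and be trivial elsewhere. Then $\xi$ is spin, $k_d(Y)=G_t\oplus F_0$ and $k_{d+1}(Y)=G_1$.

Let $w\colon S^d\to S^3\vee S^{d-2}$ be the attaching map of the top cell of $S^3\times S^{d-2}$. It is zero in homology. Since $k_*(S^3\times S^{d-2})=0$, its class generates $k_d(S^3\vee S^{d-2})=\Zz$. Composing $w$ with maps $S^{d-2}\to M(G_t,d-2)$, we see that every element of $G_t$ is the class of a $d$-sphere which is zero in homology and on which both bundles are trivial. Hence every $(g,y)\in G_t\oplus F_0$ is the class of a $d$-sphere with homology class $y$, on which $\cA$ is trivial and $\xi$ is $\kappa\theta(y)$.

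For each basis element $y$ of $F_1$, attach a $(d+1)$-cell along such a sphere of class $(-\theta(y),y)$. Both bundles extend, because $\theta(y)\in G_t$. The attaching maps are linearly independent in homology, and $G_t\oplus F_0$ modulo their classes is $G_0$. All assertions now follow from the exact sequences of the pair $(X,Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exist}]
Apply Lemma~\ref{lem:X} to $G_i=K_i(A)$ and the given homomorphism. Let $a$ represent $u=[1]$, and let $\psi$ be the composite of $a$ with the given map $M\to S^d$. Then $\psi^*\xi\cong TM$, and $\psi^*\cA$ is trivialized. The image of $[M]$ in $K_d(S^d)$ is the generator of $\tilde K_d(S^d)$ plus a multiple of the class of a point. The latter vanishes in $k_*(X)$, because $k_*(S^3)=0$. So $\psi_*[M]=[1]$. Traces vanish on torsion, so (X2) holds, and Theorem~\ref{thm:manifolds} applies.
\end{proof}

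\begin{proof}[Proof of Corollary~\ref{cor:spl}]
Let $A$ be the given algebra. We use the following facts from \cite{GL} (see also \cite[\S1.1]{IR}). All densely defined lower semicontinuous traces of $A$ are bounded, and $T=T(A)$ is a non-empty metrizable Choquet simplex. The range of the pairing $\rho\colon K_0(A)\to\Lambda$ contains no strictly positive function. Stably projectionless classifiable C*-algebras are determined by their K-groups, their traces together with their norms, and the pairing.

Apply Lemma~\ref{lem:X} with $d=3$, $G_i=K_i(A)$ and $\kappa=0$. Define $v$ by $v\circ e=\rho$ and $v[S^3]=1$. Since $M$ is parallelizable, a map $\psi\colon M\to S^3\subseteq X$ of degree one is part of a marking. Let $O$ be $M$ minus a point. As $H^3(O;\Zz)=0$, the bundle $\psi^*\cA|_O$ is trivial. Theorem~\ref{thm:real} and Lemma~\ref{lem:models} give a classifiable C*-algebra $B=C^*_r(G|_O,\Sigma)$ with C*-diagonal $C_0(O)$.

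By minimality, every invariant Radon measure on $O$ extends uniquely to a finite invariant measure on $M$, and such a measure has no atoms. So all densely defined lower semicontinuous traces of $B$ are bounded, and its tracial states are given by the $\nu_\tau|_O$. Thus $B$ has the same K-groups, traces, norms and pairing as $A$. It is stably projectionless, since no $K_0$-class is strictly positive on traces. Hence $B\cong A$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bla} B. Blackadar, \emph{Symmetries of the CAR algebra}, Ann. of Math. 131 (1990).
\bibitem{CW} A. L. Carey and B.-L. Wang, \emph{Thom isomorphism and push-forward map in twisted K-theory}, J. K-Theory 1 (2008).
\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying *-homomorphisms I: Unital simple nuclear C*-algebras}, arXiv:2307.06480.
\bibitem{CHS} L. O. Clark, A. an Huef and A. Sims, \emph{The equivalence relations of local homeomorphisms and Fell algebras}, New York J. Math. 19 (2013).
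\bibitem{DPS} R. Deeley, I. Putnam and K. Strung, \emph{Constructing minimal homeomorphisms on point-like spaces and a dynamical presentation of the Jiang-Su algebra}, J. Reine Angew. Math. 742 (2018).
\bibitem{EEK} S. Echterhoff, H. Emerson and H. J. Kim, \emph{KK-theoretic duality for proper twisted actions}, Math. Ann. 340 (2008).
\bibitem{EHS} E. Effros, D. Handelman and C.-L. Shen, \emph{Dimension groups and their affine representations}, Amer. J. Math. 102 (1980).
\bibitem{EGLN} G. Elliott, G. Gong, H. Lin and Z. Niu, \emph{On the classification of simple amenable C*-algebras with finite decomposition rank, II}, arXiv:1507.03437.
\bibitem{ES} S. Evington and P. Sibbel, \emph{Every classifiable simple C*-algebra has a C*-diagonal}, arXiv:2611.04648.
\bibitem{GL} G. Gong and H. Lin, \emph{On classification of non-unital amenable simple C*-algebras, III and IV}, Ann. K-Theory 7 (2022) and 9 (2024).
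\bibitem{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\cZ$-stable C*-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. 42 (2020).
\bibitem{Gro} M. Gromov, \emph{Stable mappings of foliations into manifolds}, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969).
\bibitem{GWY} E. Guentner, R. Willett and G. Yu, \emph{Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and C*-algebras}, Math. Ann. 367 (2017).
\bibitem{Hae} A. Haefliger, \emph{Feuilletages sur les vari\'et\'es ouvertes}, Topology 9 (1970).
\bibitem{IR} N. A. Ivanov and A. I. Raad, \emph{Every classifiable stably finite C*-algebra has an untwisted \'etale groupoid model}, arXiv:2611.16079.
\bibitem{KS} D. Kerr and G. Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. 374 (2020).
\bibitem{Kum} A. Kumjian, \emph{On C*-diagonals}, Canad. J. Math. 38 (1986).
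\bibitem{Kum88} A. Kumjian, \emph{An involutive automorphism of the Bunce-Deddens algebra}, C. R. Math. Rep. Acad. Sci. Canada 10 (1988).
\bibitem{Li18} X. Li, \emph{Every classifiable simple C*-algebra has a Cartan subalgebra}, Invent. Math. 219 (2020).
\bibitem{Li22} X. Li, \emph{Constructing Menger manifold C*-diagonals in classifiable C*-algebras}, Int. Math. Res. Not. (2022), no. 23.
\bibitem{Lin} E. Lindenstrauss, \emph{Lowering topological entropy}, J. Anal. Math. 67 (1995).
\bibitem{McC} M. C. McCord, \emph{Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. 33 (1966).
\bibitem{OW} L. Obermeyer and W. Winter, \emph{A C*-diagonal in the Jiang-Su algebra via entangled matrix cones}, arXiv:2607.03129.
\bibitem{Phi} A. Phillips, \emph{Smooth maps transverse to a foliation}, Bull. Amer. Math. Soc. 76 (1970).
\bibitem{Poe} V. Po\'enaru, \emph{On regular homotopy in codimension 1}, Ann. of Math. 83 (1966).
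\bibitem{Ren} J. Renault, \emph{Cartan subalgebras in C*-algebras}, Irish Math. Soc. Bull. 61 (2008).
\bibitem{Tik} A. Tikuisis, \emph{Nuclear dimension, $\cZ$-stability, and algebraic simplicity for stably projectionless C*-algebras}, Math. Ann. 358 (2014).
\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear C*-algebras}, Ann. of Math. 185 (2017).
\bibitem{Win04} W. Winter, \emph{Decomposition rank of subhomogeneous C*-algebras}, Proc. London Math. Soc. 89 (2004).
\bibitem{Win10} W. Winter, \emph{Decomposition rank and $\cZ$-stability}, Invent. Math. 179 (2010).
\end{thebibliography}

\end{document}
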